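\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eproof}{{\mbox{\ }~\hfill\mbox{\large $\Box$}\par\vskip 10pt}}
\newcommand{\pf}{\noindent{\bf Proof}}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Perfect shielding by two-phase conductivities and the failure of size estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

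\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $n\ge3$, any compact subset of a body with connected boundary can be shielded exactly by a scalar conductivity taking only two finite positive values: every solution of the conductivity equation is constant on that set. The proof rests on a construction of two-phase media with finitely many exactly prescribed Cauchy data. As a consequence, an inclusion of arbitrary shape and conductivity, which may fill almost all of the body, can leave the whole Dirichlet-to-Neumann map unchanged. Thus there is no size estimate for bounded measurable backgrounds, however many measurements are used, and uniqueness in Calder\'on's problem fails for two-phase conductivities.
\end{abstract}

\section{Introduction}

This paper is about the limits of the size estimate problem for a discontinuous background. One applies a voltage to the surface of a body $\Omega$ of known conductivity $A$ and wants to bound the volume of a possible inclusion $D$, such as a tumor or a defect, by the change in the dissipated power. Bounds of this kind go back to \cite{kss,ar,ars}, where $A$ is at least Lipschitz. They express the fact that the gradient of a nonconstant solution of
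\begin{equation}\label{eq}
\dv(A\nabla u)=0\quad\mbox{in}\quad\Omega\subset\R^n
\end{equation}
cannot be small on a large set. In the plane, quasiregular mappings give such information for every bounded measurable $A$, and Nguyen and Wang \cite{nw} used them to treat discontinuous backgrounds. In higher dimensions, Francini, Lin, Vessella and Wang \cite{flvw} derived three-region inequalities and size estimates from the Carleman estimate of \cite{dflvw}, for $A$ Lipschitz on both sides of a $C^2$ interface. See \cite{cw,fvw} for further developments. Liu \cite{liu} has recently shown that an inclusion of definite sign always changes the power in a scalar background of class $C^{0,1/2}$. These results leave open whether any regularity of the background is needed when $n\ge3$, at least if all boundary measurements may be used.

We show that it is needed, even for a mixture of two homogeneous isotropic materials. Let $n\ge3$, let $\Omega$ be a bounded domain with connected complement, and let $\overline D\subset\Omega$. For every large constant $k$ we construct an open set $E$, with closure in $\Omega\setminus\overline D$, such that for
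\begin{equation}\label{gam}
A=\gamma\,{\rm Id},\qquad \gamma=1+(k-1)\chi_E,
\end{equation}
\emph{every solution of \eqref{eq} is constant on $D$} (Theorem~\ref{shield}). The set $E$ consists of countably many Lipschitz grains, no two of which touch. It acts as a perfect Faraday cage, although the equation is uniformly elliptic. Whatever is placed in $D$, the Dirichlet-to-Neumann map stays the same. In particular, two mixtures of the same two materials can have identical boundary measurements while the good conductor fills less than one percent of the first and more than ninety-nine percent of the second (Theorem~\ref{size}).

Let us compare this with the known negative results. Pli\'s \cite{pl} and Miller \cite{mi} constructed H\"older continuous matrix coefficients for which one particular solution vanishes on an open set. Daud\'e, Kamran and Nicoleau \cite{dkn} deduced nonuniqueness for the anisotropic problem with data on a part of the boundary. For full data, the closest result is the recent preprint \cite{oai}, which gives two distinct bounded measurable scalar conductivities in a ball of $\R^3$ with the same Dirichlet-to-Neumann map. We do not use it, and Theorem~\ref{size} extends its conclusion to all $n\ge3$ and to conductivities which are ordered and two-valued. The ordering is what matters for size estimates, and it is a severe requirement. By the energy inequalities of \cite{kss,ars}, an inclusion of definite sign is invisible only if the gradients of \emph{all} solutions vanish on it. As far as we know, the only media previously known to hide an open set in this way are degenerate: perfect conductors, perfect insulators, and singular cloaks such as those of Greenleaf, Lassas and Uhlmann \cite{glu}. The uniformly elliptic versions of these cloaks \cite{ksvw} are approximate. Unlike a cloak, our shield is not claimed to be invisible itself. Uniqueness does hold for bounded measurable scalar conductivities in the plane \cite{ap}, and for Lipschitz inclusions with connected complement in a known smooth background \cite{is}.

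The main ingredient is Theorem~\ref{cell}. It says that finitely many boundary voltages, together with the currents assigned to them by a positive nonlocal kernel, are up to a constant factor the exact Cauchy data of a two-phase medium. In Section~2 we realize such data by an infinite resistor network which becomes finer near the boundary. In Section~3 we replace the nodes by grains and the resistors by narrow gaps. This creates small interactions of unbounded range. They can be cancelled exactly by retuning the gaps, because only finitely many potentials are involved. In Section~4 we assemble rescaled copies of finitely many such cells, in such a way that certain local averages of any solution satisfy an exact discrete Laplace equation on a graph joined to the outside at a single vertex. Section~5 contains the application to size estimates.

Several of our tools have a history. Narrow gaps between good conductors were used as resistors by Keller \cite{ke}; see also \cite{bk}. Camar-Eddine and Seppecher \cite{cs} showed that nonlocal Dirichlet forms in three dimensions are limits of conductivities whose contrast tends to infinity, and Theorem~\ref{cell} is an exact counterpart at finite contrast. The Voronoi network of Section~2 is the classical finite volume scheme \cite{egh}. The exponential decay of constrained energy minimizers is familiar from numerical homogenization \cite{mp}.

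\section{Networks with prescribed Cauchy data}

In this section and the next, $T\subset\R^n$, $n\ge3$, is a bounded connected open set with Lipschitz boundary and outer normal $\nu$. We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. Linear operations act on vector-valued functions componentwise.

\begin{definition}\label{adm}
A pair $m,g\in L^\infty(\partial T;\R^N)$ is admissible if $1,m_1,\dots,m_N$ are linearly independent and
\begin{equation}\label{ker}
g(x)=\int_{\partial T}K(x,y)\,(m(x)-m(y))\,dS(y)
\end{equation}
for a symmetric kernel $K$ which is bounded above and below by positive constants.
\end{definition}

Whenever \eqref{ker} holds, we say that $K$ generates $g$. Any map $g$ generated by a bounded symmetric kernel is \emph{balanced}, by which we mean that $\int g=0$ and that the matrix $\int g\otimes m$ is symmetric. The converse holds on any finite measure space.

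\begin{lemma}\label{bal}
Let $m,f$ be bounded $\R^N$-valued maps on a finite measure space, with $1,m_1,\dots,m_N$ linearly independent and $f$ balanced. Then $f$ is generated by a symmetric kernel with $\|K\|_\infty\le C\|f\|_\infty$. The constant depends only on bounds for the total mass, for $m$, and for the inverse of the Gram matrix of $1,m_1,\dots,m_N$.
\end{lemma}

\pf. Subtracting a constant, we assume $\int m=0$. Put $G=\int m\otimes m$, $B=\int f\otimes m$ and
\[
K(x,y)=G^{-1}m(x)\cdot BG^{-1}m(y)-f(x)\cdot G^{-1}m(y)-f(y)\cdot G^{-1}m(x).
\]
Then $K$ is symmetric, $\int K(x,y)\,dy=0$ and $\int K(x,y)m(y)\,dy=-f(x)$.\eproof

In particular, admissibility is preserved by balanced perturbations of $g$ which are small in $L^\infty$.

We now set up the discrete geometry. Let $d(x)=\dist(x,\partial T)$. There are a smooth vector field $Y$ and $h_0>0$ such that, with $\Psi_t(x)=x+tY(x)$, the map $(x',t)\mapsto\Psi_t(x')$ is bi-Lipschitz from $\partial T\times[0,h)$ onto $\overline T\setminus\Psi_h(\overline T)$ for $h\le h_0$ (see \cite{hmt}). We regard $t$ as a Lipschitz function on $T$, equal to $h_0$ outside the collar. Then $t\simeq d$.

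For a small $\kappa>0$, let $X\subset T$ be a maximal set such that $|x-y|\ge\kappa\max(d(x),d(y))$ for distinct $x,y\in X$. We call its points \emph{sites}. Every $z\in T$ is within $2\kappa d(z)$ of a site. Two sites are adjacent if $|x-y|\le\frac12\min(d(x),d(y))$, and $\rho$ denotes the resulting graph distance. This graph is connected and has bounded degree, and
\begin{equation}\label{rho}
d(y)\le2^{\rho(x,y)}d(x),\qquad |x-y|\le2^{\rho(x,y)}d(x).
\end{equation}
Since $T$ is Lipschitz, $|x-y|\le L\min(d(x),d(y))$ implies $\rho(x,y)\le C(L)$. Moreover, a ball of radius $r'\ge r$ contains $O((r'/r)^{n-1})$ sites with $d\simeq r$. Hence
\begin{equation}\label{count}
\sum_{x\in X}d(x)^{n-1/2}<\infty,\qquad \sum_{x\in X,\ |x-y|\le Ld(y)}d(x)^n\le C(L)\,d(y)^n.
\end{equation}
For $1\le l\le n$, let $x^{\pm l}$ be a site nearest to the point obtained by moving $x$ by $\pm\sqrt\kappa\,d(x)$ in the $l$-th coordinate direction. We fix $\kappa\le1/100$ so small that the following hold. The sites $x^{\pm l}$ are adjacent to $x$, and their convex hull contains a ball with center $x$ and radius $\simeq d(x)$. The vectors $(x^l-x)/d(x)$, $1\le l\le n$, form a uniformly nondegenerate basis. Finally, $\frac12\le t(y)/t(z)\le2$ whenever $|y-z|\le2\sqrt\kappa\,d(z)$.

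The set of \emph{nodes} is $I=X\times\{-N,\dots,N\}$. For $i=(x,a)$ we put $p_i=x$ and $d_i=d(x)$, and we measure the distance $\rho$ between nodes through their sites. A \emph{network of range $R$}, on a set of nodes or of sites, is a symmetric real array $(c_{ij})_{i\ne j}$ such that $c_{ij}=0$ for $\rho(i,j)>R$ and
\[
\|c\|:=\sup_{i,j}d_i^{2-n}|c_{ij}|<\infty .
\]
A nonnegative network is \emph{$R$-complete} if $c_{ij}\gtrsim d_i^{n-2}$ whenever $\rho(i,j)\le R$. It is \emph{$R$-connected} if any $i,j$ with $\rho(i,j)\le R$ are joined by a chain of boundedly many edges with conductances $\gtrsim d_i^{n-2}$. A $1$-connected network on all of $I$ is $R$-connected for every $R$.

Let $\cA$ be the space of sequences $\phi$ such that $|\phi_i-\Phi(p_i)|\lesssim d_i$ for some Lipschitz function $\Phi$ on $\R^n$. The restriction of $\Phi$ to $\partial T$ is determined by $\phi$, and we denote it by $\phi$ too. For $u,\phi\in\cA$ the series
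\[
\cE_c(u,\phi)=\frac12\sum_{i,j}c_{ij}(u_i-u_j)(\phi_i-\phi_j)
\]
converges absolutely by \eqref{count}. We say that $u$ has \emph{flux} $g$ and \emph{load} $f\in\ell^1$ if
\[
\cE_c(u,\phi)=\int_{\partial T}g\phi\,dS+\sum_if_i\phi_i\qquad\mbox{for all }\phi\in\cA.
\]

Given $m\in C^2_c(\R^n;\R^N)$, we define
\begin{equation}\label{U}
U_{(x,a)}=m(x)+w_xe_a,\qquad w_x=d(x)^{3/2},
\end{equation}
where $e_1,\dots,e_N$ is the standard basis of $\R^N$, $e_0=0$ and $e_{-a}=-e_a$. The term $w_xe_a$ is small enough to leave no Cauchy data on $\partial T$, and large enough to dominate the second order Taylor remainder of $m$.

\begin{theorem}\label{net}
Let $m\in C^2_c(\R^n;\R^N)$ and $g=\partial_\nu m$, and assume that $(m,g)$ is admissible. Then there are a $1$-connected nonnegative network $c$ on $I$, and $U\in\cA^N$ satisfying \eqref{U} at all but finitely many nodes, such that
\begin{equation}\label{netid}
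\cE_c(U,\phi)=\int_{\partial T}g\phi\,dS\qquad\mbox{for all }\phi\in\cA.
\end{equation}
\end{theorem}

Before proving the theorem, we introduce two operations on networks. The first creates new edges. For a nonnegative network $c$, choose $C_0$ so that $\pi_i:=C_0d_i^{n-2}\ge2\sum_jc_{ij}$. Put $P_{ij}=c_{ij}/\pi_i$ and $P_{ii}=1-\sum_{j\ne i}P_{ij}\ge\frac12$. The \emph{square} of $c$ is the network $c'_{ij}=\frac12\sum_l\pi_lP_{li}P_{lj}$.

\begin{lemma}\label{sq}
If $u$ has flux $g$ and load $f$ for $c$, then it has flux $g$ and load $f'_i=\frac12(f_i+\sum_lP_{li}f_l)$ for $c'$. An $R$-connected network becomes, and remains, $R$-complete after a bounded number of squarings.
\end{lemma}

\pf. We have $\cE_{c'}(u,\phi)=\frac12\sum_l\pi_l\,{\rm Cov}_l(u,\phi)$, where ${\rm Cov}_l$ is the covariance for the probability $(P_{li})_i$. Also
\[
{\rm Cov}_l(u,\phi)=\sum_iP_{li}(u_i-u_l)(\phi_i-\phi_l)-(u-Pu)_l(\phi-P\phi)_l,
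\]
and $\pi_l(u-Pu)_l=f_l$. Therefore $\cE_{c'}(u,\phi)=\cE_c(u,\phi)-\frac12\sum_lf_l(\phi-P\phi)_l$, which is the first claim. The second follows from $c'_{ij}\ge c_{ij}/2$ and $c'_{ij}\ge c_{il}c_{lj}/(2\pi_l)$.\eproof

The second operation moves a load from one place to another. Let $\cV$ be the span of the constant $1$ and the components of $p=(p_i)$ and $U$. For a site $x$ put
\[
I_x=\{(x,0),(x,1),\dots,(x,N),(x^1,0),\dots,(x^n,0)\}.
\]
A basis of $\cV$ is given by $1$ and the components of
\[
\frac{p-x}{d(x)},\qquad\frac{U-m(x)-Dm(x)(p-x)}{w_x}.
\]
The matrix of its values on $I_x$ is block triangular and has a uniformly bounded inverse. So for every sequence $\phi$ there is a unique $\Pi_x\phi\in\cV$ which equals $\phi$ on $I_x$, and Taylor's formula gives
\begin{equation}\label{Pi}
|(\Pi_x\phi)_j|\lesssim\Big(1+\frac{|p_j-x|}{d(x)}\Big)^2\max_{I_x}|\phi| .
\end{equation}

\begin{lemma}\label{move}
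Let $j$ be a node, let $y_1,\dots,y_q$ be sites, and let $f\in\R^N$. For $1\le s\le q$, let $\mu_s$ be a linear functional of the values on $I_{y_s}$ with $\mu_s(1)=0$ and $\mu_s(U)=f$. Put $\ell_0(\phi)=\phi_j$, $\ell_s(\phi)=(\Pi_{y_s}\phi)_j$ and
\[
B_s(u,\phi)=\mu_s(u)\,(\ell_{s-1}-\ell_s)(\phi)+\mu_s(\phi)\,(\ell_{s-1}-\ell_s)(u).
\]
Then $B_s$ is the form of a network, of arbitrary signs, on $I_{y_{s-1}}\cup I_{y_s}$ (on $\{j\}\cup I_{y_1}$ if $s=1$), and
\[
\sum_{s=1}^qB_s(U,\phi)=f\,\big(\phi_j-(\Pi_{y_q}\phi)_j\big).
\]
\end{lemma}

\pf. The functional $\ell_{s-1}-\ell_s$ vanishes on $\cV$. Hence $B_s(1,\cdot)=0$, so the matrix of $B_s$ is symmetric with zero row sums. Such a form is $\cE_b$, where $-b_{ij}$ are its off-diagonal entries. For the same reason $B_s(U,\phi)=f\,(\ell_{s-1}-\ell_s)(\phi)$, and the sum telescopes.\eproof

\noindent{\bf Proof of Theorem~\ref{net}}. We shall choose a large number $M$, a distance $R$, a small weight $\tau$ and a small thickness $h$, in this order. Until the last paragraph of the proof, no constant depends on $h$. We work in the layer $T_h=\{0<t<h\}$, with
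\[
X_h=\{x\in X:t(x)\le h/2\},\qquad I_h=X_h\times\{-N,\dots,N\}.
\]

\step{Step 1. A network for the affine functions.} Let $V_x$, $x\in X_h$, be the Voronoi cells of $X_h$ intersected with $T_h$. Every $z\in V_x$ satisfies $|z-x|\lesssim d(x)\simeq d(z)$. This is clear if $t(z)\le h/4$. If $t(z)>h/4$, then $|z-x|\lesssim h$ and $t(x)\ge h/8$. Indeed, otherwise the segment $[z,x]$ would contain a point with $t=h/4$ having $x$ as a nearest site.

Let $F_{xy}$ be the common facet of $V_x$ and $V_y$, and put $c_{xy}=|F_{xy}|/|x-y|$. For $\phi\in\cA$, the function equal to $\phi_x$ on $V_x$ has bounded variation in $T_h$ and trace $\phi$ on $\partial T$. Since $F_{xy}$ is orthogonal to $x-y$, the integral of its distributional gradient is $\cE_c(p,\phi)$. The divergence theorem now shows that
\begin{equation}\label{pload}
p\ \mbox{ has flux }\nu\mbox{ and load }\ -\int_{\partial T}\sigma_i\,\nu_h\,dS .
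\end{equation}
Here $\nu_h=({\rm cof}\,D\Psi_h)\nu=\nu+O(h)$, and $\sigma_x$ is the trace of $\chi_{V_x}$ on $\{t=h\}$, composed with $\Psi_h$. These weights satisfy
\begin{equation}\label{sig}
\sigma_i\ge0,\qquad\sum_i\sigma_i=1,\qquad\supp\sigma_i\subset B(p_i,Ch),\qquad\sigma_i=0\ \mbox{ unless }d_i\simeq h .
\end{equation}
We write $s_i=\int_{\partial T}\sigma_i\,dS$. By Lemma~\ref{sq}, squaring preserves \eqref{pload} and \eqref{sig}, with $\sigma_i$ replaced by $\frac12(\sigma_i+\sum_lP_{li}\sigma_l)$.

For any given $R$ and all small $h$, this network is $R$-connected. To see this, let $\rho(x,y)\le R$. Using the collar coordinates, join $x$ to $y$ by a polygonal path of length $\lesssim d(x)$ at distance $\gtrsim d(x)$ from $\partial T_h$. Translate it by the vectors of a ball of radius $\simeq d(x)$, so small that the translates keep these properties and still run from $V_x$ to $V_y$. Only boundedly many facets are met. The vectors for which a facet $F$ is met have measure $\lesssim d(x)|F|$, and almost every translate avoids the faces of codimension two. So some translate crosses only facets of area $\gtrsim d(x)^{n-1}$.

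\step{Step 2. Edges which support $w$.} Call a site $x=\Psi_t(x')$ \emph{deep} if $t\le h/(8M)$. For such $x$, let $x^*$ be a site nearest to $\Psi_{Mt}(x')$. Then
\[
Mt(x)/2\le t(x^*)\le2Mt(x)\le h/4,\qquad|x^*-x|\lesssim Md(x).
\]
Let $c^*$ be the network with conductance $d(x)^{n-2}$ on each pair $\{x,x^*\}$. A given site equals $y^*$ for $O(M^{n-1})$ sites $y$. Thus $\sum_yc^*_{xy}\le CMd(x)^{n-2}$ and
\[
\Big|\sum_yc^*_{xy}(y-x)\Big|\le CMd(x)^{n-1},
\]
while for deep $x$
\[
\sum_yc^*_{xy}(w_y-w_x)\ge(C^{-1}M^{3/2}-CM)\,d(x)^{n-2}w_x .
\]
Here $C$ is independent of $M$. Since the sites $x^{\pm l}$ surround $x$, there are numbers $b_{xy}\ge0$, $y\ne x$, vanishing unless $y$ is one of these sites, such that
\begin{equation}\label{side}
\sum_y(c^*_{xy}+b_{xy})(y-x)=0,\qquad\sum_{y\ne x}b_{xy}\le CMd(x)^{n-2}.
\end{equation}
The array $b$ need not be symmetric. We take $b_{xy}=0$ when $t(x)>h/4$, so that only sites of $X_h$ occur. Now fix $M\ge4$ so large that
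\begin{equation}\label{lift}
\sum_yc^*_{xy}(w_y-w_x)-w_x\sum_{y\ne x}b_{xy}\ge2d(x)^{n-2}w_x\qquad\mbox{for deep }x.
\end{equation}

If $x\in X_h$ and $t(x)\ge h/(16M)$, then by \eqref{sig} there is a site $y$ with $\rho(x,y)\le C(M)$ and $s_y\gtrsim h^{n-1}$. Fix $R$ larger than $C(M)$ and than $2+\sup\rho(x,x^*)$. Square the network of Step~1 until it is $R$-complete, and then once more. Keeping the notation $c,\sigma_i,s_i$ for the result, we have
\begin{equation}\label{slow}
s_i\gtrsim h^{n-1}\qquad\mbox{if}\quad t(p_i)\ge h/(16M).
\end{equation}

\step{Step 3. A network on $I_h$.} Define $\hat c$ as follows, where $a\ne0$ and all other conductances are zero:
\[
\begin{aligned}
\hat c_{(x,a),(y,a)}&=\tau^2c_{xy}+\tau c^*_{xy},\qquad\hat c_{(x,a),(y,0)}=\tau b_{xy},\\
\hat c_{(x,0),(y,0)}&=(1-2N\tau^2)c_{xy}-2N\tau(c^*_{xy}+b_{xy}+b_{yx}).
\end{aligned}
\]
The second formula includes $y=x$. We put $b_{xx}=d(x)^{n-2}$ if $x$ is not deep. For deep $x$ we define $b_{xx}$ by
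\begin{equation}\label{vert}
\sum_y(\tau c_{xy}+c^*_{xy})(w_y-w_x)=w_x\sum_yb_{xy}.
\end{equation}
By \eqref{lift} and the $R$-completeness of $c$, we can fix $\tau$ so small that $b_{xx}\simeq d(x)^{n-2}$ and $\hat c_{(x,0),(y,0)}\ge c_{xy}/2$. Then $\hat c$ is nonnegative and $R$-connected. Writing $\phi^a_x=\phi_{(x,a)}$, we have
\[
\begin{aligned}
\cE_{\hat c}(p,\phi)={}&(1-2N\tau^2)\,\cE_c(p,\phi^0)+\tau^2\sum_{a\ne0}\cE_c(p,\phi^a)\\
&+\tau\sum_{a\ne0}\sum_x(\phi^a_x-\phi^0_x)\sum_y(c^*_{xy}+b_{xy})(x-y).
\end{aligned}
\]
The rearrangement is legitimate because $|\phi^a_x-\phi^0_x|\lesssim d(x)$. The last term vanishes by \eqref{side}. So \eqref{pload}, \eqref{sig} and \eqref{slow} hold for $\hat c$, with $\sigma_{(x,0)}=(1-2N\tau^2)\sigma_x$ and $\sigma_{(x,a)}=\tau^2\sigma_x$ for $a\neq0$.

Next we compute the flux and the load of $U=m(p)+W$, where $W_{(x,a)}=w_xe_a$. By \eqref{count}, $\sum\hat c_{ij}|W_i-W_j|<\infty$. Hence $W$ has flux zero and load $\sum_j\hat c_{ij}(W_i-W_j)$. This load vanishes at the nodes $(x,0)$, because $e_{-a}=-e_a$, and at the other nodes over deep sites, by \eqref{vert}. Elsewhere it is $O(h^{n-1/2})$, which is $O(h^{1/2}s_i)$ by \eqref{slow}.

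For $m(p)$, put $r_{ij}=m(p_i)-m(p_j)-Dm(p_i)(p_i-p_j)$, which is $O(d_i^2)$ on the edges of $\hat c$. Then
\[
(m(p_i)-m(p_j))(\phi_i-\phi_j)=\big(\phi_iDm(p_i)-\phi_jDm(p_j)\big)(p_i-p_j)+\phi_ir_{ij}+\phi_jr_{ji}.
\]
We sum over the edges and apply \eqref{pload} to the test sequences $\phi\,\partial_lm(p)$. Adding the contribution of $W$, we find that
\begin{equation}\label{Uload}
U\ \mbox{ has flux }g\mbox{ and load }\ -\int_{\partial T}\sigma_i\,g\,dS+O(h^{1/2}s_i)+O(d_i^n).
\end{equation}
Squaring preserves \eqref{sig}, \eqref{slow} and \eqref{Uload}. So we may assume that $\hat c$ is $R$-complete.

\step{Step 4. Removing the load near $\partial T$.} Denote by $f_j$ the term $O(d_j^n)$ in \eqref{Uload}. If $p_j$ is not deep, this term is $O(hs_j)$. If $p_j$ is deep, put $y_1=p_j$ and $y_{s+1}=y_s^*$, and stop at the first site $y_q$ which is not deep. Apply Lemma~\ref{move} with $f=f_j$ and
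\[
\mu_s(\phi)=\frac1{w_{y_s}}\sum_{a=1}^N(f_j\cdot e_a)\big(\phi_{(y_s,a)}-\phi_{(y_s,0)}\big).
\]
Since $|p_j-y_s|\lesssim d(y_s)$, the functionals $\ell_s$ are uniformly bounded by \eqref{Pi}. For a fixed site $y$, the absolute values of the conductances of all the forms $B_s$ with $y_s=y$ therefore add up to at most
\[
\frac C{w_y}\sum_{|p_j-y|\lesssim d(y)}d_j^n\lesssim d(y)^{n-3/2}\lesssim h^{1/2}d(y)^{n-2}.
\]
Thus the sum of all these forms, over $j$ and $s$, is the form of a network on $I_h$ of range $R$ and norm $O(h^{1/2})$. We subtract it from $\hat c$. For small $h$ the result is still nonnegative and $R$-complete.

By Lemma~\ref{move}, each term $f_j\phi_j$ has now been replaced by $f_j(\Pi_{y_q}\phi)_j$. By \eqref{count} and \eqref{Pi}, these terms add up to a load of size $O(h^n)$, carried by nodes at which \eqref{slow} applies. So \eqref{Uload} now holds without its last term.

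\step{Step 5. Closing the network.} The set $I_+=\{i:s_i>0\}$ is finite. Between distinct nodes of $I_+$ we add the conductances
\[
\int_{\partial T}\int_{\partial T}K(x,y)\sigma_i(x)\sigma_j(y)\,dS(x)\,dS(y)\gtrsim s_is_j .
\]
Since $|U_i-m|\lesssim h$ on $\supp\sigma_i$, it follows from \eqref{ker} that they add $\int\sigma_ig\,dS+O(hs_i)$ to the load of $U$. The load is now $s_i\tilde f_i$, with $|\tilde f_i|\lesssim h^{1/2}$.

We test with $\phi=1$ and with the components of $U$, and recall that $g$ is balanced. This shows that $\tilde f$ is balanced with respect to the map $U$ and the measure $(s_i)$ on $I_+$. The Gram matrix of $(1,U)$ for this measure tends to that of $(1,m)$ as $h\to0$. By Lemma~\ref{bal}, we can cancel the load by changing each of the added conductances by $O(h^{1/2})s_is_j$. We fix $h$ so small that they remain positive. Then \eqref{netid} holds on $I_h$.

Finally, choose $i_0\in I_+$. Join each of the finitely many nodes $i\in I\setminus I_h$ to $i_0$ by a unit conductance, and redefine $U_i=U_{i_0}$ there. This does not affect \eqref{netid}. Every node is joined by a chain to $I_+$, and any two nodes of $I_+$ are joined by an edge, so the graph is connected. Since only finitely many pairs with $\rho\le1$ are not contained in $I_h$, the network is $1$-connected.\eproof

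\section{Two-phase conductivities with prescribed Cauchy data}

We now turn the network of Theorem~\ref{net} into a conductivity.

\begin{theorem}\label{cell}
Let $m\in C_c^2(\R^n;\R^N)$, and assume that $(m,\partial_\nu m)$ is admissible on $\partial T$. There is $\lambda_0$ such that for every $\lambda\ge\lambda_0$ and every $k\ge k_0(\lambda)$ one can find a set $E$, a countable union of Lipschitz domains with disjoint closures contained in $T$, with the following property. If $\gamma=1+(k-1)\chi_E$ and $v\in H^1(T;\R^N)$ solves $\dv(\gamma\nabla v)=0$ with $v=m$ on $\partial T$, then
\begin{equation}\label{cellid}
\int_T\gamma\nabla v\cdot\nabla u\,dx=\lambda\int_{\partial T}u\,\partial_\nu m\,dS\qquad\mbox{for all }u\in H^1(T).
\end{equation}
\end{theorem}

Let $U$ be given by Theorem~\ref{net}, and define $\cV$ with this $U$. Constants may now depend on everything chosen in Section~2. For the finitely many sites $x$ such that \eqref{U} fails somewhere on $I_x$, we redefine $I_x=I_{x_0}$ and $\Pi_x=\Pi_{x_0}$, where $x_0$ is any one of the other sites. By \eqref{rho} and \eqref{Pi}, we then have for all $x$ and $j$
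\begin{equation}\label{Pi2}
|(\Pi_x\phi)_j|\lesssim4^{\rho(x,j)}\max_{I_x}|\phi| .
\end{equation}
Choose $R_1\ge1$ bounding the $\rho$-diameter of $\{(x,0)\}\cup I_x\cup I_y$ for all adjacent $x,y$. Choose $\Delta\ge1$ such that $\rho$-balls of radius $r$ contain $O(\Delta^r)$ nodes, and put $\theta=2^{-n-3}\Delta^{-2}$. The next lemma says that, as far as $U$ is concerned, rapidly decaying interactions are equivalent to local ones.

\begin{lemma}\label{loc}
For each $l\in I$, let $(S^l_{ij})_{i,j\in I}$ be a symmetric matrix with zero row sums such that
\[
|S^l_{ij}|\le\omega\,d_l^{n-2}\theta^{\rho(l,i)+\rho(l,j)} .
\]
Then there is a network $b=b(S)$ of range $R_1$, with $\|b\|\le C_1\omega$, such that
\[
\sum_{l,i,j}S^l_{ij}U_i\phi_j=\cE_b(U,\phi)\qquad\mbox{for all }\phi\in\cA,
\]
where the sum over $l$ is taken last. For fixed $\omega$, the map $S\mapsto b(S)$ is continuous for entrywise convergence.
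\end{lemma}

\pf. Write $S^l(u,\phi)=\sum_{i,j}S^l_{ij}u_i\phi_j$. Given $l$ and $j$, let $r=\rho(l,j)$ and fix a shortest chain of sites $y_1=p_j,\dots,y_q=p_l$. Apply Lemma~\ref{move} with
\[
\mu_s(\phi)=\sum_iS^l_{ij}(\Pi_{y_s}\phi)_i,\qquad f=\sum_iS^l_{ij}U_i .
\]
By \eqref{Pi2}, the norm of $\mu_s$ is $\lesssim\omega d_l^{n-2}(4\theta)^r$, and that of $\ell_s$ is $\lesssim4^r$. A site $y$ lies on the chains of $O(\Delta^{2r})$ pairs $(l,j)$ at distance $r$, and $d_l\le2^rd(y)$ for these pairs. So the absolute values of the conductances of all the forms $B_s$ with $y_s=y$ add up to at most
\[
C\omega\,d(y)^{n-2}\sum_{r\ge0}\big(2^{n-2}\cdot16\,\theta\Delta^2\big)^r\le2C\omega\,d(y)^{n-2}.
\]
For fixed $l$, the sum of $B_s(U,\phi)$ over $j$ and $s$ is $S^l(U,\phi)-S^l(U,\Pi_{p_l}\phi)$. The missing term is the value at $(U,\phi)$ of the symmetric form $S^l(\Pi_{p_l}\,\cdot\,,\Pi_{p_l}\,\cdot\,)$. This is the form of a network on $I_{p_l}$ with conductances $O(\omega d_l^{n-2})$. We let $b$ be the sum of all these networks. The bounds above justify the rearrangements, and continuity follows by dominated convergence.\eproof

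\noindent{\bf Proof of Theorem~\ref{cell}}. By Theorem~\ref{net} and Lemma~\ref{sq}, there are $a_0>0$ and a nonnegative network $c^0$, of some range $R_2\ge R_1$, which satisfies \eqref{netid} and has $c^0_{ij}\ge a_0d_i^{n-2}$ for $\rho(i,j)\le R_1$. The set
\[
\cC=\{c^0+b:\ b\mbox{ has range }R_1,\ \|b\|\le a_0\}
\]
consists of nonnegative networks. It is convex, and it is compact for entrywise convergence. We shall associate a conductivity with each $c\in\cC$. The construction involves two small numbers $\eta,\varepsilon$ and the contrast $k$, chosen in this order, and we put $\lambda=\eta^n/\varepsilon$. All estimates are uniform in $c\in\cC$ and in the nodes. The dependence on $\eta$ and $\varepsilon$ is indicated.

\step{Step 1. Drawing the graph in $T$.} An edge is a pair $e=\{i,j\}$ of distinct nodes with $\rho(i,j)\le R_2$, and we put $d_e=\min(d_i,d_j)$. We represent the node $i$ by a point $z_i\in B(p_i,\kappa d_i)$. We represent $e$ by a polygonal path from $z_i$ to $z_j$ which follows a shortest chain of sites. Each path has its own intermediate corners, at least two and boundedly many of them. Every corner lies in a ball $B(x,\kappa d(x))$ with $x\in X$, and consecutive corners belong to equal or adjacent sites. Thus a segment starting near $x$ stays in $B(x,\frac23d(x))$.

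Fix $\rho_0$ so large that two segments are at distance $\gtrsim d$ from each other, where $d$ is the larger of their distances to $\partial T$, unless the sites of their four ends have $\rho$-diameter at most $\rho_0$. Each site has boundedly many corners, the points $z_i$ included. We choose the corners one after another. A new corner near $x$ is taken at distance $\gtrsim d(x)$ from the affine hull of any three or fewer earlier corners whose sites are within distance $\rho_0$ of $x$. This is possible because these hulls are bounded in number and have dimension at most $2<n$.

Any four or fewer nearby corners now span a uniformly nondegenerate simplex. It follows that segments have length $\simeq d$, and that two segments with a common end make an angle $\gtrsim1$. Two segments with no common end are at distance $\gtrsim d$, and so are a corner and a segment not ending at it.

Let $V_i$ now denote the Voronoi cell of $z_i$ in $T$, relative to the points $z_j$, $j\in I$. It is convex, lies in $B(z_i,d_i/8)$, and contains a ball with center $z_i$ and radius $\simeq d_i$.

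\step{Step 2. The grains.} Let $V_i'$ be the set of points of $V_i$ at distance greater than $\sqrt\eta\,d_i$ from $\partial V_i$, and also from the affine hull of $\{z_i\}\cup L$ for every segment $L$ which meets $B(z_i,d_i/2)$. Again because $n\ge3$,
\begin{equation}\label{fill}
|V_i\setminus V_i'|\lesssim\sqrt\eta\,|V_i| .
\end{equation}
The \emph{body} of $i$ is the open $\eta d_i$-neighborhood of $\bigcup_{y\in V'_i}[z_i,y]$. For small $\eta$, it is at distance $\gtrsim\sqrt\eta\,d_i$ from $\partial V_i$ and from every segment $L$ not ending at $z_i$. For $\partial V_i$ this follows from convexity. For a nearby segment $L$, note that $z_i+s(y-z_i)$ is at distance $\gtrsim d_i$ from $L$ when $s$ is small, and at distance at least $s\sqrt\eta\,d_i$ in any case.

On the path of $e=\{i,j\}$, select a segment $[z',z'']$ between two intermediate corners, with $z'$ on the side of $z_i$. The \emph{gap} $G_e$ is the right circular cylinder with axis on this segment, centered at its midpoint, which has
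\[
\mbox{height }\ \varepsilon d_e\qquad\mbox{and base area }\ \eta^nc_{ij}d_e .
\]
Its radius $r_e$ may be zero, and is less than $\eta d_e$ for small $\eta$. We take $\varepsilon$ much smaller than $\eta$. The \emph{arm} of $i$ along $e$ is the union of two sets. One is the open $\eta d_e$-neighborhood of the path from $z_i$ to $z'$. The other is the interior of the convex hull of $B(z',\eta d_e)$ and the nearer base of $G_e$. The \emph{grain} $E_i$ is the union of the body and the arms of $i$. We put
\[
E=\bigcup_iE_i,\qquad\gamma=1+(k-1)\chi_E .
\]

The ball of radius $3\eta d_e$ about the center of $G_e$ meets no body, and no arm other than the two arms along $e$. Away from these balls, distinct grains are at distance $\gtrsim\eta d$ from each other. Each grain is a union of convex pieces, and pieces which come close to one another contain a common ball of radius $\simeq\eta d_i$ about a corner. So near each of its points a grain coincides with a set which is star-shaped with respect to such a ball. Hence the sets $d_i^{-1}E_i$ are Lipschitz domains, with extension, trace and Poincar\'e constants depending only on $\eta$.

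\step{Step 3. Constrained minimizers.} Put $B_i=B(z_i,\eta d_i)\subset E_i$ and
\[
\mathbf a(u,v)=\int_T\gamma\nabla u\cdot\nabla v,\qquad\mathbf a_l(u)=\int_{V_l}\gamma|\nabla u|^2 .
\]
For $\phi\in\cA$, let $\tilde\phi$ minimize $\mathbf a(u,u)$ among the $u\in H^1(T)$ whose mean on $B_i$ is $\phi_i$ for all $i$. Such functions exist: add to $\Phi$ suitable bumps of height $O(d_i)$ supported in the balls $B_i$. Poincar\'e's inequality on the cells $V_i$ gives $(\tilde\phi-\Phi)/d\in L^2(T)$, so the trace of $\tilde\phi$ is $\phi$. The map $\phi\mapsto\tilde\phi$ is linear, $\tilde1=1$, and
\begin{equation}\label{orth}
\mathbf a(\tilde\phi,\psi)=0\qquad\mbox{if $\psi\in H^1(T)$ has mean zero on every }B_i .
\end{equation}

We claim that there is $q_0$, independent of $\eta,\varepsilon,k$, such that
\begin{equation}\label{dec}
\mathbf a_l(\tilde\phi)\le\Big(C\eta^{1/(2n)}+\frac{C_{\eta,\varepsilon}}k\Big)\max_{\rho(l,l')\le q_0}\mathbf a_{l'}(\tilde\phi)\qquad\mbox{if }\phi_i=0\mbox{ for }\rho(l,i)\le q_0 .
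\end{equation}
Write $u=\tilde\phi$, and let $H$ be the maximum on the right. Let $O$ be the union of the cells which meet $B(z_l,d_l/2)$. We take $q_0$ so large that the cells within distance $q_0$ of $l$ cover $O$ and a neighborhood of every grain meeting $O$. For such a grain $E_j$, the function $u$ has mean zero on $B_j$. So $u|_{E_j}$ has an extension $u_j$, supported in that neighborhood and vanishing on all other grains, with $\|\nabla u_j\|_{L^2}\le C_{\eta,\varepsilon}\|\nabla u\|_{L^2(E_j)}$. Taking $\psi=u_j$ in \eqref{orth}, we get
\begin{equation}\label{grain}
k\|\nabla u\|_{L^2(E_j)}\le C_{\eta,\varepsilon}H^{1/2}.
\end{equation}
Thus the grains contribute at most $C_{\eta,\varepsilon}H/k$ to $\mathbf a_l(u)$.

The function $u'=u-\sum_ju_j$ vanishes on $E\cap O$. By \eqref{fill}, H\"older's inequality and the Sobolev--Poincar\'e inequality on each cell,
\[
\|u'\|_{L^2(O)}\le C\eta^{1/(2n)}d_l\|\nabla u'\|_{L^2(O)} .
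\]
Let $\zeta$ be a cutoff function equal to $1$ on $V_l$ and supported in $B(z_l,d_l/2)$, with $|\nabla\zeta|\lesssim1/d_l$. Taking $\psi=\zeta^2u'$ in \eqref{orth} and using \eqref{grain}, we obtain
\[
\int\zeta^2|\nabla u|^2=\sum_j\int\zeta^2\nabla u\cdot\nabla u_j-2\int\zeta u'\nabla u\cdot\nabla\zeta\le\Big(\frac{C_{\eta,\varepsilon}}k+C\eta^{1/(2n)}\Big)H .
\]
This proves \eqref{dec}.

We now fix $\eta$ so small that, for $k\ge k_0(\varepsilon)$, the factor in \eqref{dec} is at most $(2^{-n}\theta^2)^{q_0}$. From here on constants may depend on $\eta$. Iteration gives
\begin{equation}\label{dec2}
\mathbf a_l(\tilde\phi)\lesssim(2^{-n}\theta^2)^q\max_{\rho(l,l')\le q}\mathbf a_{l'}(\tilde\phi)\qquad\mbox{if }\phi_i=0\mbox{ for }\rho(l,i)\le q .
\end{equation}
Let $\Theta_i$ be the minimizer with mean $1$ on $B_i$ and mean $0$ on the other balls. For fixed $k$, comparison with a bump function shows that the energies of the $\Theta_i$ are bounded. So $\tilde\phi-\sum_{\rho(l,i)\le q}\phi_i\Theta_i$ has energy $O(\Delta^{2q})$. Applying \eqref{dec2} to it and letting $q\to\infty$, we find
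\begin{equation}\label{series}
\nabla\tilde\phi=\sum_i\phi_i\nabla\Theta_i,\qquad\sum_i\nabla\Theta_i=0\qquad\mbox{in }L^2(V_l).
\end{equation}

\step{Step 4. Comparison with the network.} Let $\delta_i$ be the distance to $E_i$, and let $\delta_i'$ be the distance to $E\setminus E_i$. The function
\[
\vartheta_i=\frac{\delta_i'}{\delta_i+\delta_i'}\,\min\Big\{1,\Big(2-\frac{\delta_i}{\eta d_i}\Big)_+\Big\}
\]
equals $1$ on $E_i$ and $0$ on the other grains. It is supported in boundedly many cells, and it is affine across each gap $G_e$ with $i\in e$. Let $\xi_i$ be the vector field equal to $\nabla\vartheta_i$ on these gaps and to zero elsewhere. Then $\sum_i\xi_i=0$. The dimensions of the gaps were chosen so that
\begin{equation}\label{gaps}
\int_T\Big(\sum_iu_i\xi_i\Big)\cdot\Big(\sum_j\phi_j\xi_j\Big)=\lambda\,\cE_c(u,\phi),\qquad u,\phi\in\cA .
\end{equation}

We have $|\nabla\vartheta_i|\lesssim(\delta_i+\delta_i')^{-1}+d_i^{-1}$, which is $O(1/d_i)$ away from the balls of radius $3\eta d_e$ about the gaps. In such a ball, use coordinates $(y,s)\in\R^{n-1}\times\R$ centered at the center of $G_e$, with $s$ along the axis. The two arms lie in the sets $\{\pm s\ge\varepsilon d_e/2,\ |y|\le r_e+|s|\}$, and together with $\overline{G_e}$ they cover $\{|y|<r_e\}$. For $|y|\ge r_e$ it follows that $\delta_i+\delta'_i\gtrsim\varepsilon d_e+|s|+|y|-r_e$. Integrating, we get
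\begin{equation}\label{fringe}
\int_T|\nabla\vartheta_i-\xi_i|^2\lesssim d_i^{n-2}|\log\varepsilon| .
\end{equation}

The function $\psi=\Theta_i-\vartheta_i$ has mean zero on every $B_j$, so $\mathbf a(\psi,\psi)=-\int_T\nabla\vartheta_i\cdot\nabla\psi$ by \eqref{orth}. The integral of $\xi_i\cdot\nabla\psi$ over $G_e$ is $(\varepsilon d_e)^{-1}$ times the difference of the integrals of $\psi$ over the two bases. By the trace and Poincar\'e inequalities in the two grains, it is at most $C_\varepsilon d_i^{(n-2)/2}k^{-1/2}\mathbf a(\psi,\psi)^{1/2}$ in absolute value. Increasing $k_0(\varepsilon)$ and using \eqref{fringe}, we conclude that $\mathbf a(\psi,\psi)\lesssim d_i^{n-2}|\log\varepsilon|$.

Beyond a bounded distance $q_1$ from $i$ we have $\Theta_i=\psi$, and there we apply \eqref{dec2} with $q=\rho(l,i)-q_1-1$. In view of \eqref{rho} and \eqref{fringe}, we obtain for all $l$ and $i$
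\begin{equation}\label{close}
\begin{aligned}
\|\sqrt\gamma\,\nabla\Theta_i-\xi_i\|_{L^2(V_l)}&\lesssim|\log\varepsilon|^{1/2}\,d_l^{(n-2)/2}\theta^{\rho(l,i)},\\
\|\xi_i\|_{L^2(V_l)}&\lesssim\varepsilon^{-1/2}\,d_l^{(n-2)/2}\theta^{\rho(l,i)},
\end{aligned}
\end{equation}
with constants independent of $\varepsilon$ and $k$.

\step{Step 5. Tuning the gaps.} Define
\[
S^l_{ij}(c)=\frac1\lambda\int_{V_l}\big(\gamma\nabla\Theta_i\cdot\nabla\Theta_j-\xi_i\cdot\xi_j\big).
\]
By \eqref{series} and \eqref{close}, these matrices satisfy the hypotheses of Lemma~\ref{loc} with $\omega=C(\varepsilon|\log\varepsilon|)^{1/2}$. For all small $\varepsilon$, that is, for all large $\lambda$, we have $C_1\omega\le a_0$. Then $c\mapsto c^0-b(S(c))$ maps $\cC$ into itself.

This map is continuous. Indeed, if a sequence of networks converges entrywise, the corresponding conductivities converge almost everywhere. The balls $B_i$ do not depend on $c$, so each $\Theta_i$ converges in $H^1(T)$. Each $\xi_i$ converges in $L^2(T)$ as well. By the Schauder--Tychonoff theorem there is $c\in\cC$ with $c+b(S(c))=c^0$. For this $c$, we deduce from \eqref{series}, \eqref{gaps}, Lemma~\ref{loc} and \eqref{netid} that
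\[
\frac1\lambda\,\mathbf a(\tilde U,\tilde\phi)=\cE_c(U,\phi)+\sum_lS^l(U,\phi)=\cE_{c^0}(U,\phi)=\int_{\partial T}\phi\,\partial_\nu m\,dS,\qquad\phi\in\cA .
\]
Given a Lipschitz function $u$, let $\phi_i$ be its mean on $B_i$. Then $\phi\in\cA$, and $\mathbf a(\tilde U,u)=\mathbf a(\tilde U,\tilde\phi)$ by \eqref{orth}. By density, $v=\tilde U$ satisfies \eqref{cellid} for all $u\in H^1(T)$. In particular $v$ solves the equation in $T$, and its trace is $m$.\eproof

\section{Perfect shielding}

Theorem~\ref{cell} controls finitely many solutions in one cell. By putting infinitely many cells together, we can control all solutions.

\begin{theorem}\label{shield}
Let $n\ge3$, let $\Omega\subset\R^n$ be a bounded connected open set with connected complement, and let $F\subset\Omega$ be compact. There is $k_0$ such that for every $k\ge k_0$ one can find an open set $E$ with $\overline E\subset\Omega\setminus F$, a countable union of Lipschitz domains with disjoint closures, with the following property. If $\gamma=1+(k-1)\chi_E$, then every $u\in H^1_{loc}(\Omega)$ satisfying
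\[
\dv(\gamma\nabla u)=0\quad\mbox{in}\quad\Omega
\]
is constant in a neighborhood of $F$.
\end{theorem}

We first need a criterion for admissibility.

\begin{lemma}\label{crit}
Let $m\in L^\infty(\partial T;\R^N)$ and $g=\alpha m$, where $\alpha\ge0$ is bounded and $\int g=0$. Let $\Gamma\subset\partial T$ be a measurable set with $\inf_\Gamma\alpha>0$. Assume that there is a nondegenerate simplex in $\R^N$ such that each vertex is the value of $m$ on a subset of $\Gamma$ of positive measure, and such that $m(\partial T\setminus\Gamma)$ lies in a compact subset of its interior. Then $(m,g)$ is admissible.
\end{lemma}

\pf. Linear independence is clear. The kernel $K_0(x,y)=\alpha(x)\alpha(y)/\int\alpha$ generates $g$ and is bounded below on $\Gamma\times\Gamma$ by a positive constant. For small $\tau>0$ and $x\notin\Gamma$, the point $m(x)+\tau\int(m(x)-m(y))\,dS(y)$ lies in the simplex. Using its barycentric coordinates, write it as $\int q(x,y)m(y)\,dS(y)$, where $q(x,\cdot)$ is a uniformly bounded probability density on $\Gamma$. Put $q(x,\cdot)=0$ for $x\in\Gamma$, and let
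\[
K_1(x,y)=\tau q(x,y)+\tau q(y,x)+\tau^2 .
\]
The map generated by $K_1$ vanishes outside $\Gamma$, is balanced, and is $O(\tau)$. By Lemma~\ref{bal} it is also generated by a symmetric kernel $K_2=O(\tau)$ supported in $\Gamma\times\Gamma$. For small $\tau$, the kernel $K_0+K_1-K_2$ is at least $\tau^2$, and it generates $g$.\eproof

\noindent{\bf Proof of Theorem~\ref{shield}}. We may enlarge $F$ so that it is connected. Take the union of the closed cubes of a fine grid which meet $F$, and add the bounded components of its complement. Let $\Omega_0$ be the interior of the resulting set. Then $F\subset\Omega_0$, both $\overline{\Omega_0}$ and its complement are connected, and $\overline{\Omega_0}\subset\Omega$ because $\R^n\setminus\Omega$ is connected. After a dilation we may assume that the grid is $\Z^n$.

Let $r(x)$ be the distance from $x$ to $\Omega_0$ in the maximum norm. Fix a power of two $\delta\le1/4$ such that $\Omega_1=\{r<\delta\}$ has its closure in $\Omega$. We shall construct $E$ in $\Omega_1\setminus\overline{\Omega_0}$ and prove that $\nabla u=0$ in $\Omega_0$.

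\step{Step 1. The cells.} For $j\ge1$, the layer $\{2^{-j}\delta\le r\le2^{1-j}\delta\}$ is tiled by closed dyadic cubes $Q$ of side $\ell_Q=2^{-j}\delta$. The corners of these cubes which do not lie on $\partial\Omega_1$ will be called \emph{vertices}. For a vertex $a$, the number $\ell_a=r(a)$ is one of the numbers $2^{-j}\delta$, and we let $J_a$ be the open cube with center $a$ and side $\ell_a/4$. We add one more vertex $o$, which stands for the whole of $\partial\Omega_1$, and put
\[
\ell_o=\delta,\qquad J_o=\{7\delta/8<r<\delta\}.
\]
The sets $J_a$ have disjoint closures. We write $a\sim Q$ if $J_a$ meets $Q$. For $a\ne o$ this means that $a\in Q$. Let
\[
T_Q={\rm int}\,Q\setminus\bigcup_{a\sim Q}\overline{J_a}.
\]
We call the sets $T_Q$ and $J_a$ \emph{cells}. They tile $\Omega_1\setminus\overline{\Omega_0}$; see Figure~\ref{fig}.

Near each boundary point, the characteristic function of a cell is monotone in every coordinate, so the cell has Lipschitz boundary. The cells are connected. For $J_o$ this holds because it is the intersection of the connected open sets $\{r<\delta\}$ and $\{r>7\delta/8\}$, whose union is $\R^n$. Up to translations and dyadic dilations there are only finitely many local configurations of cells. We make all the choices below in the same way for equal configurations.

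\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.1]
\clip (0,-0.6) rectangle (8,4.05);
\fill[gray!15] (0,-0.6) rectangle (8,0);
\draw (0,0) -- (8,0);
\foreach \y in {0.25,0.5,1,2} \draw (0,\y) -- (8,\y);
\foreach \x in {0,...,4} \draw (2*\x,2) -- (2*\x,4);
\foreach \x in {0,...,8} \draw (\x,1) -- (\x,2);
\foreach \x in {0,...,16} \draw (\x/2,0.5) -- (\x/2,1);
\foreach \x in {0,...,32} \draw (\x/4,0.25) -- (\x/4,0.5);
\filldraw[fill=gray!50] (-1,3.5) rectangle (9,4);
\foreach \x in {0,...,8} \filldraw[fill=gray!50] (\x-0.25,1.75) rectangle (\x+0.25,2.25);
\foreach \x in {0,...,16} \filldraw[fill=gray!50] (\x/2-0.125,0.875) rectangle (\x/2+0.125,1.125);
\foreach \x in {0,...,32} \filldraw[fill=gray!50] (\x/4-0.0625,0.4375) rectangle (\x/4+0.0625,0.5625);
\node at (4,3.75) {$J_o$};
\node at (3,2.9) {$T_Q$};
\node at (4,2) {$\scriptstyle J_a$};
\node at (4,-0.3) {$\Omega_0$};
\end{tikzpicture}
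\caption{A schematic section of the shield. The cells $J_a$ are dark and the cells $T_Q$ are white. The pattern continues down to $\partial\Omega_0$.}
\label{fig}
\end{figure}

\step{Step 2. A partition of unity.} We need smooth functions $\varphi_a\ge0$ on $\R^n\setminus\overline{\Omega_0}$, with $\sum_a\varphi_a=1$, such that
\begin{equation}\label{pu}
\varphi_a=1\mbox{ on }J_a,\qquad\varphi_a=0\mbox{ on }Q\mbox{ unless }a\sim Q,\qquad\partial_\nu\varphi_a=0\mbox{ on all faces of cells}.
\end{equation}
Take the interior of $\bigcup_{Q\sim a}Q$, including $\R^n\setminus\Omega_1$ in the union if $a=o$. Remove from it the sets $\overline{J_b}$, $b\ne a$, and call the result $O_a$. These open sets cover $\R^n\setminus\overline{\Omega_0}$. Indeed, $\overline{J_a}\subset O_a$, and all the cubes through a given point contain a common corner, because their intersection is a face of a smallest one.

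Choose a smooth function which is positive in $O_a$ and zero elsewhere, and compose it with the map
\[
x_l\mapsto x_l-\frac s{2\pi}\sin\frac{2\pi x_l}s,\qquad1\le l\le n,\qquad s=\ell_a/16 .
\]
This homeomorphism preserves $O_a$. The composition $\omega_a$ has zero normal derivative on the hyperplanes $x_l\in s\Z$, which contain all the faces meeting $O_a$. Then $\varphi_a=\omega_a/\sum_b\omega_b$ satisfies \eqref{pu}.

\step{Step 3. The Cauchy data.} For $a\sim Q$, choose a point $x_{Qa}\in\partial T_Q\cap\partial J_a$ such that the ball $B(x_{Qa},\ell_Q/32)$ has one half in $T_Q$ and the other half in $J_a$. We call the disc between the two halves a \emph{port}. Let $y=(y',y_n)$ be the vector $(x-x_{Qa})/\ell_Q$, written in coordinates in which the $y_n$-axis points into $J_a$. Define
\[
b_{Qa}(x)=\big(\beta(y')+y_n\psi(y')\big)\zeta(y_n).
\]
Here $\beta,\psi,\zeta$ are fixed smooth functions supported within distance $1/64$ of the origin, and $\zeta=1$ near $0$. We require that $-\frac12\le\beta\le\beta_0$, and that $\beta$ takes each of the values $-\frac12$ and $\beta_0$ on some disc. We take
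\[
\psi=(1-\tau)\psi_-+\tau\psi_+,
\]
where $\psi_\pm\ge0$ have integral one, $\psi_+>0$ on $\{\beta\ge\beta_0/2\}$, $\psi_->0$ on $\{\beta\le-\frac14\}$, and $\supp\psi_-\subset\{\beta<0\}$. The small positive numbers $\beta_0$ and $\tau$ are chosen below.

Consider a cell with $N+1$ ports. We identify $\R^N$ with the space of vectors indexed by these ports whose entries have sum zero. The orthogonal projections of the coordinate vectors on this space are the vertices of a regular simplex centered at $0$. We denote them by $e_a$ for the cell $T_Q$ and by $e_Q$ for the cell $J_a$. Define
\[
m=\sum_{a\sim Q}(\varphi_a+b_{Qa})\,e_a\quad\mbox{for }T_Q,\qquad m=-\sum_{Q\sim a}\ell_Q^{2-n}b_{Qa}\,e_Q\quad\mbox{for }J_a .
\]
These maps are smooth near the closure of the cell, and $\partial_\nu m=0$ off the ports. We check that $(m,\partial_\nu m)$ is admissible in both cases.

For $T_Q$, on the port leading to $J_a$ we have $m=(1+\beta)e_a$ and $\partial_\nu m=\ell_Q^{-1}\psi\,e_a$. Off the ports, $m$ lies in the convex hull of the $e_a$. Also $\int\partial_\nu m=0$, since $\sum e_a=0$. So Lemma~\ref{crit} applies, with $\Gamma=\{\beta\ge\beta_0/2\}$ and the simplex with vertices $(1+\beta_0)e_a$.

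For $J_a$, on the port leading to $T_Q$ we have $m=-\ell_Q^{2-n}\beta\,e_Q$ and $\partial_\nu m=\ell_Q^{1-n}\psi\,e_Q$. Off the ports, $m=0$. Suppose first that $\tau=0$. Take $\Gamma=\{\beta\le-\frac14\}$ and the simplex with vertices $\frac12\ell_Q^{2-n}e_Q$, whose interior contains $0$. Outside $\Gamma$, the values of $m$ have the form $s\ell_Q^{2-n}e_Q$ with $-\beta_0\le s\le\frac14$. So Lemma~\ref{crit} applies if $\beta_0$ is small. Passing to $\tau>0$ changes $\partial_\nu m$ by a map of size $O(\tau)$ which has integral zero and is pointwise collinear with $m$. This change is balanced, so the pair remains admissible for small $\tau$. Since there are finitely many types of cells, one choice of $\beta_0$ and $\tau$ serves for all.

We apply Theorem~\ref{cell} to one cell of each type, with a common $\lambda$ and any sufficiently large $k$. We transport the resulting grains to the other cells by translations and dilations, which preserve \eqref{cellid}. This defines $E$ and $\gamma$.

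\step{Step 4. An exact discrete energy.} Let $u$ be a solution in $\Omega$. Denote by $u_{Qa}$ its average on the port between $T_Q$ and $J_a$, with weight $\psi$. For a vertex $a$ and numbers $f=(f_Q)_{Q\sim a}$, let $v_f$ solve $\dv(\gamma\nabla v_f)=0$ in $J_a$ with boundary values $\sum_Qf_Q\ell_Q^{2-n}b_{Qa}$. The expression
\[
\frac1\lambda\int_{J_a}\gamma\nabla v_f\cdot\nabla u+\sum_{Q\sim a}f_Qu_{Qa}
\]
is linear in $f$. If $\sum_Qf_Q=0$, the boundary values of $v_f$ are $-m\cdot f$, and the expression vanishes by \eqref{cellid}. It is therefore a multiple of $\sum_Qf_Q$. In other words, there is a number $u_a$ such that
\begin{equation}\label{junction}
\frac1\lambda\int_{J_a}\gamma\nabla v_f\cdot\nabla u=\sum_{Q\sim a}f_Q(u_a-u_{Qa})\qquad\mbox{for all }f .
\end{equation}
This argument applies to any function in $H^1(J_a)$. So $u\mapsto u_a$ is a bounded linear functional on $H^1(J_a)$, which takes the value $1$ on the constant $1$. Up to scaling, there are only finitely many such functionals.

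Put $Q^*=T_Q\cup\bigcup_{a\sim Q}J_a$. By the trace and Poincar\'e inequalities, any two of the numbers $u_a$, $u_{Qa}$ with $a\sim Q$, and the means of $u$ on the cells of $Q^*$, differ by at most
\begin{equation}\label{osc}
C\ell_Q^{1-n/2}\|\nabla u\|_{L^2(Q^*)} .
\end{equation}
Let $\bar u_Q$ be the arithmetic mean of the numbers $u_a$, $a\sim Q$, and put $f_{Qa}=\ell_Q^{n-2}(u_a-\bar u_Q)$. Let $v$ be the function which solves $\dv(\gamma\nabla v)=0$ in each cell and agrees on the boundary of each cell with
\[
\sum_au_a\varphi_a+\sum_Q\sum_{a\sim Q}(u_a-\bar u_Q)\,b_{Qa}.
\]
The traces of $v$ match across the faces, and $v=u_o$ on $\partial\Omega_1$. The sets $Q^*$ have bounded overlap, so \eqref{osc} and scaling give
\[
\int_{\Omega_1\setminus\Omega_0}\Big(|\nabla v|^2+\frac{|v-u|^2}{r^2}\Big)\le C\int_{\Omega_1\setminus\Omega_0}|\nabla u|^2 .
\]
Hence $v-u$, extended by zero to $\Omega_0$, belongs to $H^1(\Omega_1)$, as one sees by cutting off near $\{r=0\}$. That is, if we put $v=u$ in $\Omega_0$, then $v-u_o\in H^1_0(\Omega_1)$.

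On $\partial T_Q$ we have $v=\bar u_Q+m\cdot(u_a)_{a\sim Q}$, so \eqref{cellid} gives
\[
\frac1\lambda\int_{T_Q}\gamma\nabla v\cdot\nabla u=\sum_{a\sim Q}f_{Qa}u_{Qa}=\sum_{a\sim Q}f_{Qa}(u_{Qa}-\bar u_Q).
\]
In $J_a$ we have $v=u_a+v_f$ with $f_Q=f_{Qa}$, and \eqref{junction} applies. We add these identities over all cells. The series converge absolutely by \eqref{osc}, and the port averages $u_{Qa}$ cancel. Testing the equation for $u$ with $v-u_o$, we arrive at
\[
0=\int_{\Omega_1}\gamma\nabla u\cdot\nabla v=\lambda\sum_Q\ell_Q^{n-2}\sum_{a\sim Q}(u_a-\bar u_Q)^2+\int_{\Omega_0}|\nabla u|^2 .
\]
Thus $\nabla u=0$ in $\Omega_0$, and $u$ is constant on the component of $\Omega_0$ which contains $F$.\eproof

\section{Size estimate}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain with connected complement, and let $D$ be a measurable set with $\overline D\subset\Omega$. Let $A$ be the background conductivity, and let $\hat A$ be the conductivity of the inclusion. Both are bounded, symmetric and uniformly elliptic. We put $A_D=A\chi_{\Omega\setminus D}+\hat A\chi_D$ and denote the Dirichlet-to-Neumann maps by $\Lambda_A$ and $\Lambda_{A_D}$. For a voltage $\phi\in H^{1/2}(\partial\Omega)$, the powers without and with the inclusion are
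\[
W_0=\langle\Lambda_A\phi,\phi\rangle,\qquad W=\langle\Lambda_{A_D}\phi,\phi\rangle .
\]
The upper size estimates of \cite{ars,flvw} assume that $\hat A-A$ is uniformly positive or uniformly negative, and they have the form
\begin{equation}\label{upper}
|D|\le C\Big|\frac{W_0-W}{W_0}\Big|^{1/p}.
\end{equation}
We now show that no bound of this kind holds for two-phase backgrounds, even if $C$ and $p$ may depend on $A$ and $\phi$ and the inclusion is a ball.

\begin{theorem}\label{size}
Let $\Omega$ be as above.
\begin{description}
\item[(i)] For every measurable $D$ with $\overline D\subset\Omega$ and every sufficiently large $k$, there is a background $A$ of the form \eqref{gam}, equal to the identity near $\overline D\cup\partial\Omega$, such that $\Lambda_{A_D}=\Lambda_A$ for every $\hat A$. In particular $W=W_0$ for every voltage.
\item[(ii)] For every $\epsilon\in(0,1)$ and every sufficiently large $k$, there are open sets $E_1\subset E_2$, with closures in $\Omega$, such that
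\[
|E_1|<\epsilon|\Omega|,\qquad|E_2|>(1-\epsilon)|\Omega|,
\]
and such that the conductivities $1+(k-1)\chi_{E_1}$ and $1+(k-1)\chi_{E_2}$ have the same Dirichlet-to-Neumann map.
\end{description}
\end{theorem}

\pf. (i) Apply Theorem~\ref{shield} with $F=\overline D$. Let $u$ solve \eqref{eq} with boundary values $\phi$. Since $\nabla u=0$ on $D$, we have $A_D\nabla u=A\nabla u$ in $\Omega$. So $u$ is also the solution for $A_D$, and it has the same boundary current.

(ii) Choose an open set $D$ with $\overline D\subset\Omega$ and $|D|>(1-\epsilon)|\Omega|$. Apply (i) with $\hat A=k\,{\rm Id}$, and take $E_1=E$ and $E_2=E\cup D$.\eproof

\begin{remark}
For the conductivity of Theorem~\ref{shield}, every solution vanishes on a fixed open set after a constant is subtracted. So the three-region inequality of \cite{flvw} and the propagation of smallness of \cite{cw} do not extend to two-phase media with arbitrary geometry. The shield also works in the opposite direction. Let $G\in L^2(\Omega;\R^n)$ be supported in $F$, and let $w\in H^1_0(\Omega)$ solve $\dv(\gamma\nabla w)=\dv G$. Then $\int_\Omega(\gamma\nabla w-G)\cdot\nabla u=0$ for every solution $u\in H^1(\Omega)$, so $w$ has zero Cauchy data on $\partial\Omega$. Thus no distribution of dipoles in $F$ can be detected from outside.
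\end{remark}

\begin{remark}
The assumption $n\ge3$ is necessary, by \cite{ap}. In part (ii) the contrast must tend to infinity as $\epsilon\to0$. Indeed, for the voltage $\phi=x_1$, the common value of $W/|\Omega|$ is at most the arithmetic mean of the first conductivity and at least the harmonic mean of the second. This gives $k\le(1+\epsilon k)^2$. We do not know whether some open set can be shielded when $k$ is arbitrarily close to $1$, or by a continuous conductivity.
\end{remark}

\end{document}
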